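\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimT}{\dim_{\mathrm T}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Split}{\mathbf{Split}}\newcommand{\Lft}{\mathbf{Left}}
\newcommand{\Rgt}{\mathbf{Right}}\newcommand{\NC}{\mathbf{NC}}
\newcommand{\Osc}{\mathbf{Osc}}\newcommand{\Ord}{\mathbf{Ord}}
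\newcommand{\lk}[2]{\draw[red,very thick](#1,-1)--(0,0)--(#2,1);}
\newcommand{\typ}[4]{\begin{tikzpicture}[scale=.55]\path(-1.3,0)--(1.3,0);
\foreach\xa in{#1}{\draw(0,0)--(\xa,-1);}\foreach\xb in{#2}{\draw(0,0)--(\xb,1);}
#3\fill(0,0)circle(3pt);\node at(0,-1.7){$#4$};\end{tikzpicture}}

\begin{document}
\title{The fifteen types of points in the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A typical point of the directed landscape has one geodesic leaving it in each time direction, and no geodesic passes through it. We determine everything else that can happen. The type of a point records its backward geodesic germs, its forward geodesic germs, and which pairs of them join to form a geodesic. We show that almost surely exactly fifteen types occur, and we compute the Hausdorff dimension of each. In particular, there are points with three disjoint geodesics in one time direction and two in the other, but none with three in both. No geodesic passes through a $3$-star, or through a point that is atypical in both time directions. The dimensions come from a single formula, which contains Dauvergne's dimensions for geodesic stars and Bhatia's exponent $1/3$ for atypical stars on a geodesic.
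\end{abstract}
\maketitle

\begin{figure}[h]
\centering
\typ{0}{0}{}{5}\typ{-.6,.6}{0}{}{4}\typ{0}{-.6,.6}{}{4}\typ{-.6,.6}{-.6,.6}{}{3}%
\typ{-.8,0,.8}{0}{}{2}\typ{0}{-.8,0,.8}{}{2}\typ{-.8,0,.8}{-.6,.6}{}{1}\typ{-.6,.6}{-.8,0,.8}{}{1}

\medskip
\typ{0}{0}{\lk{0}{0}}{3}\typ{-.6,.6}{0}{\lk{-.6}{0}}{1}\typ{-.6,.6}{0}{\lk{.6}{0}}{1}%
\typ{0}{-.6,.6}{\lk{0}{-.6}}{1}\typ{0}{-.6,.6}{\lk{0}{.6}}{1}%
\typ{-.6,.6}{0}{\lk{-.6}{0}\lk{.6}{0}}{0}\typ{0}{-.6,.6}{\lk{0}{-.6}\lk{0}{.6}}{0}
\caption{The fifteen types and their dimensions in the $1{:}2{:}3$ metric. Time runs upward. Thick red paths are geodesics that pass through the point.}
\end{figure}

\section{Introduction}

In the directed landscape \cite{DOV22}, as in Liouville quantum gravity and the Brownian sphere, geodesics merge with one another. Near a typical point there is therefore very little to see, and the interesting geometry sits on exceptional sets: the points that geodesics pass through, and the points from which several disjoint geodesics emerge. For the Brownian web, the simplest coalescing system in the plane, there is a complete list of the local pictures that occur \cite{TW98,FINR06}, and this list is a basic tool in its study. The aim of this paper is to obtain the complete list for the directed landscape.

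The directed landscape is the scaling limit of the integrable models of last passage percolation \cite{DOV22,DV21}. It is a random continuous function $\cL$ on $\RR^4_\uparrow=\{(x,s;y,t):s<t\}$. Its restrictions to disjoint time intervals are independent, and for $s<r<t$,
\[
\cL(x,s;y,t)=\max_{z\in\RR}\big(\cL(x,s;z,r)+\cL(z,r;y,t)\big).
\]
A continuous path $\gamma\colon[s,t]\to\RR$, which we identify with its graph, is a \emph{geodesic} if $\cL(u;v)+\cL(v;w)=\cL(u;w)$ for any three points $u,v,w$ on it with increasing times. Any pair of points in $\RR^4_\uparrow$ is joined by a geodesic, and for a fixed pair it is a.s.\ unique.

Points with several disjoint geodesics are called stars. They were introduced for the Brownian sphere in \cite{Mie13}, and their dimensions there were found in \cite{MQ20,LG22}. In the directed landscape, following the estimates of \cite{Ham20}, stars with two arms were studied on a fixed time line in \cite{BGH21,BGH22}, and on vertical lines and in the plane in \cite{GZ22}. Dauvergne \cite{Dau23} then computed the dimensions of all stars and classified the geodesic networks between pairs of points; see \cite{DP26,RS26} for further classifications of networks, including those of semi-infinite geodesics.

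These results describe the geodesics that leave a point in one time direction. What happens in the two directions at once is less well understood. Bhatia \cite{Bha22} showed that the interaction can be strong: stars occupy a set of times of dimension $2/3$ along a vertical line, but only $1/3$ along a geodesic. We determine the interaction in every case.

\subsection{The main result}
Two geodesics starting at $p$ have the same \textbf{forward germ} if they agree on an initial interval. \textbf{Backward germs} are defined in the same way for geodesics ending at $p$. Distinct germs are disjoint near $p$, apart from $p$ itself (Lemma \ref{lem:germs}), so the germs in each direction are ordered from left to right. A point with at least $k$ germs in one of the two directions is a $k$-star.

We write $\dim$ for Hausdorff dimension in the $1{:}2{:}3$ metric
\[
d\big((x,s),(y,t)\big)=|x-y|^{1/2}+|s-t|^{1/3},
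\]
in which the plane has dimension $5$. We write $\dimT A$ for the usual Hausdorff dimension of the set of times of points of $A$. Thus $\dim A\ge 3\dimT A$. The two closest earlier results are as follows.

\begin{proposition}[{\cite[Theorem 1.5]{Dau23}}]\label{prop:dau}
Almost surely, the $2$-stars have dimension $4$, the $3$-stars have dimension $2$, and there are no $4$-stars.
\end{proposition}

\begin{proposition}[{\cite[Theorem 4]{Bha22}}]\label{prop:bha}
Almost surely, the set $A$ of $2$-stars in the interior of the geodesic from $(0,0)$ to $(0,1)$ has $\dimT A=1/3$.
\end{proposition}

A backward germ and a forward germ at $p$ are \textbf{linked} if they are the two halves of a geodesic that has $p$ as an interior point. Suppose $p$ has exactly $\ell$ backward germs and $k$ forward germs. Its \textbf{type} is the $\ell\times k$ matrix whose $(i,j)$ entry is $1$ if the $i$th backward germ is linked to the $j$th forward germ, and $0$ otherwise. Let $0_{\ell\times k}$ denote the zero matrix.

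\begin{theorem}\label{thm:main}
Almost surely, the types that occur in the directed landscape are exactly the following fifteen. In every non-empty open set, the points of each type have the dimension shown.
\[
\begin{array}{l|c}
\text{type}&\dim\\\hline
0_{1\times1}&5\\
0_{2\times1},\ 0_{1\times2}&4\\
0_{2\times2}&3\\
0_{3\times1},\ 0_{1\times3}&2\\
0_{3\times2},\ 0_{2\times3}&1\\\hline
(1)&3\\
(1\ 0),\ (0\ 1)\text{ and their transposes}&1\\
(1\ 1)\text{ and its transpose}&0
\end{array}
\]
The two types in the last row occur on countable dense sets. For every type of dimension at most $2$, we also have $\dimT=\frac13\dim$.
\end{theorem}

The theorem has two parts that go beyond Propositions \ref{prop:dau} and \ref{prop:bha}. The first is the existence and the dimensions of the types $0_{2\times2}$, $0_{3\times2}$ and $0_{2\times3}$. The second is that the list is complete. No point is a $3$-star in both directions, and an interior point of a geodesic carries at most one germ in addition to the two of that geodesic. The results of \cite{Dau23} restrict how two geodesics meet at a point interior to both. Here we must also control geodesics that simply end at the point.

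Completeness comes from the following formula. Let $\cS_{\ell,k}$ be the set of points with at least $\ell$ backward and at least $k$ forward germs. Let $\cS^{i,j}_{\ell,k}$ be the set of points at which one can choose $\ell$ backward and $k$ forward germs so that the $i$th of the former is linked to the $j$th of the latter. Put
\begin{equation}\label{eq:kappa}
\kappa_{\ell,k}=\binom\ell2+\binom k2,\qquad
\kappa^{i,j}_{\ell,k}=\kappa_{\ell,k}+ij+(\ell+1-i)(k+1-j).
\end{equation}

\begin{theorem}\label{thm:upper}
Let $1\le i\le\ell\le3$ and $1\le j\le k\le3$, and let $(\cS,\kappa)$ be either $(\cS_{\ell,k},\kappa_{\ell,k})$ or $(\cS^{i,j}_{\ell,k},\kappa^{i,j}_{\ell,k})$. Almost surely, $\cS$ is empty if $\kappa>5$, and $\dim\cS=5-\kappa$ otherwise.
\end{theorem}

For instance, $\kappa^{1,1}_{2,1}=4$, which corresponds to the exponent $1/3$ in Proposition \ref{prop:bha}.

\paragraph{\textbf{Notational comments}}
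Constants $C,c$ may change from line to line, and they never depend on the scale $\eps$, which ranges over negative powers of $2$. The parameter $\eta\in(0,1/10)$ is arbitrary but fixed in each argument. Throughout,
\begin{equation}\label{eq:aw}
a=\eps^{1-2\eta},\qquad w=\eps^{2-2\eta},\qquad\text{so that}\qquad a^2/w=\eps^{-2\eta}.
\end{equation}
A rational geodesic is one whose endpoints have rational coordinates. Almost surely, each is the unique geodesic between its endpoints.

\section{Ideas of the proof of Theorem \ref{thm:main}}

\subsubsection*{\textbf{From germs to the stationary horizon}}
We work with $\ell$ coupled stationary height functions $f_1,\dots,f_\ell$ evolving upward and $k$ others, $g_1,\dots,g_k$, evolving downward. On a fixed time line, each family is a last passage transform of independent Brownian motions. For two functions, this description was used to study stars on a geodesic in \cite{Bha22}, building on \cite{GH23}.

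A middle germ need not extend to a long geodesic, so a fixed family $f$ may not see it. We therefore use countably many independent families. One of them has $f_m$ sharply peaked on the $m$th germ for every $m$, and near the point this family agrees, up to constants, with the distances measured along the germs. Changing the initial data to localize a question is an idea that also appears in \cite{Bha22}.

\subsubsection*{\textbf{The exponent on a single time line}}
If there are $\ell$ backward germs near $x$, then the $\ell$ Brownian motions nearly avoid one another as we move left from $x$. This costs $\eps^{\binom\ell2}$. To the right of $x$ they are unconstrained, and $f_i$ is at least the top curve of an $i$-dimensional Dyson Brownian motion, up to a small error. A link between germs $i$ and $j$ forces $f_i+g_j$ to have a local maximum at $x$. On the right this costs $\eps^{ij}$, the price of keeping two Dyson Brownian motions apart.

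The cost on the left is hard to read from this representation. However, the remaining event depends only on $f$ and $g$, whose laws are symmetric under reflection. We reflect and apply the same bound again, which gives the last term of \eqref{eq:kappa}.

\subsubsection*{\textbf{The lower bounds via adapted measures}}
Backward stars depend on the past and forward stars on the future. We show that any measure adapted to the past, with temporal regularity $\alpha/3$, has forward stars in its support with temporal dimension $(\alpha-1)/3$. The proof is a second moment argument that needs no spatial decorrelation.

We apply this twice. The level curves of $f_2-f_1$ consist of backward $2$-stars and have $\alpha=3$. Varying the level adds one dimension, which gives $0_{2\times2}$. Slicing by level sets in this way is a familiar source of lower bounds in random geometry; see \cite{BGHa26}. For $0_{3\times2}$ we pull back Lebesgue measure under $(f_2-f_1,f_3-f_2)$. This way of producing $3$-stars follows the topological arguments of \cite{Gwy21,Dau23}. What we need in addition is that the resulting measure has $\alpha$ arbitrarily close to $2$.

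\begin{remark}
Applied to Lebesgue measure on a vertical segment, the same principle gives the lower bound $2/3$ of \cite{GZ22}. It does not apply to a geodesic, which depends on the future. So the drop from $2/3$ to $1/3$ is caused by this dependence, and not by the roughness of the curve.
\end{remark}

\section{Preliminaries}

\subsection{Some properties of geodesics}
The law of $\cL$ is invariant under translations, $1{:}2{:}3$ scaling, reflection in space and reversal of time \cite[Lemma 10.2]{DOV22}, \cite[Proposition 1.23]{DV21}. Also, $\EE\cL(x,s;y,t)+(x-y)^2/(t-s)$ depends only on $t-s$. We use the following further inputs.

\begin{proposition}\label{prop:inputs}
Almost surely, the following hold.
\begin{enumerate}
\item[(i)] \cite[Proposition 10.5, Corollary 10.7]{DOV22} In each endpoint, $\cL$ is locally H\"older with respect to $d$ with every exponent less than $1$. For $(s,t)$ in a compact subset of $\{s<t\}$, there is a random $C$ such that $|\cL(x,s;y,t)+(x-y)^2/(t-s)|\le C\log^2(2+|x|+|y|)$ for all $x,y$.
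\item[(ii)] \cite[Lemma 3.11]{GZ22} For $\zeta<2/3$ and $(x,s;y,t)$ in a compact subset of $\RR^4_\uparrow$, there is a random $C$ such that every geodesic $\gamma$ from $(x,s)$ to $(y,t)$ satisfies $|\gamma(r)-x|\le C(r-s)^\zeta$ and $|\gamma(r)-y|\le C(t-r)^\zeta$.
\item[(iii)] \cite[Lemmas 3.1 and 3.3]{DSV22} If the endpoints of geodesics $\gamma_n$ converge in $\RR^4_\uparrow$, then a subsequence converges, in the Hausdorff metric on graphs, to a geodesic $\gamma$. If $\gamma$ is the unique geodesic between its endpoints, then on any compact subinterval of its open time interval, $\gamma_n=\gamma$ for all large $n$.
\item[(iv)] \cite{Bha24,Dau23} Two interior points of a geodesic are joined by a unique geodesic. By \cite[Corollary 1.4]{Dau23}, any two points are joined by finitely many geodesics.
\end{enumerate}
\end{proposition}

For $x<x'$ and $y<y'$, a geodesic from $(x,s)$ to $(y',t)$ must meet a geodesic from $(x',s)$ to $(y,t)$. Exchanging their final segments gives the quadrangle inequality
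\begin{equation}\label{eq:quad}
\cL(x,s;y,t)+\cL(x',s;y',t)\ge\cL(x,s;y',t)+\cL(x',s;y,t).
\end{equation}
If equality holds, the two paths obtained are intersecting geodesics from $(x,s)$ to $(y,t)$ and from $(x',s)$ to $(y',t)$.

\begin{lemma}\label{lem:germs}
Almost surely, the following hold.
\begin{enumerate}
\item[(a)] If geodesics $\gamma_n$ converge to a geodesic $\gamma$, then on any compact subinterval of its open time interval, $\gamma_n=\gamma$ for all large $n$.
\item[(b)] Near each of its interior points, a geodesic coincides with a rational geodesic.
\item[(c)] Distinct germs at $p$ in the same direction are disjoint near $p$, except at $p$.
\item[(d)] Every short enough representative of a germ is the unique geodesic between its endpoints.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b), apply Proposition \ref{prop:inputs}(iii) to the part of $\gamma$ between two interior points, which is unique by (iv). For (c), the times at which two geodesics meet, within both open time intervals, form an interval by (iv). Either this interval reaches $p$ or it stays away from $p$.

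For (d), let $\gamma$ run from $q$ to $p$. By (iv) and (c), if $u\in\gamma$ is close enough to $p$, then each geodesic from $q$ to $p$ either avoids $u$ or agrees with $\gamma$ from $u$ onward. Any geodesic from $u$ to $p$ extends along $\gamma$ to a geodesic from $q$, so it agrees with $\gamma$.
\end{proof}

By Lemma \ref{lem:germs}(a), each set in Theorem \ref{thm:upper} is a countable union of compact sets that depend measurably on $\cL$. Its dimensions are therefore random variables.

\begin{lemma}\label{lem:01}
For each set $\cS$ in Theorem \ref{thm:upper} there are constants $\delta,\delta'$ such that almost surely $\dim(\cS\cap V)=\delta$ and $\dimT(\cS\cap V)=\delta'$ for every non-empty open $V$.
\end{lemma}
\begin{proof}
Let $X(V)$ be either dimension. Its law is the same for all open boxes with sides $h^2$ and $h^3$, $h>0$, and it depends only on $\cL$ in the time interval of the box. Each box $V$ contains infinitely many boxes $V_n$ with disjoint time intervals. The $X(V_n)$ are independent copies of $X(V)$ and are at most $X(V)$. Hence $X(V)$ a.s.\ equals its essential supremum. Every open set is a countable union of rational boxes.
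\end{proof}

\subsection{The stationary horizon}
Fix $\ell\le3$. Let $P_1,\dots,P_\ell$ be independent two-sided Brownian motions of variance $2$ with $P_m(0)=0$, where $P_m$ has drift $2m-\ell-1$. We call them the \emph{lines}. Set
\begin{equation}\label{eq:G}
G_m(y)=\max_{y=y_1\ge y_2\ge\dots\ge y_m}\Big(P_m(y_m)+\sum_{n=1}^{m-1}\big(P_n(y_n)-P_n(y_{n+1})\big)\Big),
\end{equation}
and $f_m=G_m-G_m(0)$. The maximum is attained because the drifts increase with the index. We call $f=(f_1,\dots,f_\ell)$ \emph{stationary data of size $\ell$}. It is a marginal of the stationary horizon of \cite{Bus24,SS23}.

If $f$ is independent of $\cL$, we evolve it upward from a time $s$ by
\[
f_m(q)=\max_{y\in\RR}\big(f_m(y)+\cL(y,s;q)\big),\qquad q\in\RR\times(s,\infty).
\]

\begin{proposition}[{\cite[Theorem 2.1, Appendix D]{BSS24}}]\label{prop:SH}
Each $f_m$ has the law of $P_m$, and each $f_{m+1}-f_m$ is nondecreasing. The reflected family $(f_{\ell+1-m}(-\,\cdot))_{m\le\ell}$ has the law of $f$. For every $x\in\RR$ and $t>s$, so does $(f_m(x+\cdot,t)-f_m(x,t))_{m\le\ell}$.
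\end{proposition}

An \emph{$f_m$-optimizer} to $q$ is a geodesic to $q$ from a point $(y,s)$ attaining the maximum above. If $u$ is earlier than $q$, then
\begin{equation}\label{eq:dp}
f_m(q)\ge f_m(u)+\cL(u;q),
\end{equation}
with equality when $u$ lies on an $f_m$-optimizer to $q$. The data grow at most linearly, so Proposition \ref{prop:inputs}(i) shows that starting points of optimizers are bounded locally uniformly in $q$. It follows that limits of optimizers are optimizers, and that $f_m$ is locally H\"older with respect to $d$ with every exponent less than $1$.

We also evolve independent stationary data $g$ downward from a time $T$, by $g_n(q)=\max_y(\cL(q;y,T)+g_n(y))$. The same statements hold with time reversed.

\begin{lemma}\label{lem:peak}
For any $z_1<\dots<z_\ell$ and $H>0$, with positive probability we have, for all $m$ and $y$,
\begin{equation}\label{eq:peak}
f_m(y)-f_m(z_m)\le-H\min(|y-z_m|,1)+4|y|+4|z_m|+7.
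\end{equation}
\end{lemma}
\begin{proof}
Let $\bar y$ be the point of $[z_1-1,z_\ell+1]$ nearest to $y$. Put $\psi_m(y)=-H|\bar y-z_m|$ and $\phi_m(y)=(2m-\ell-1)y+\psi_m(y)-\psi_m(0)$. By the Cameron--Martin theorem, with positive probability $|P_m(y)-\phi_m(y)|\le1+|y|/\ell$ for all $m$ and $y$. We work on this event.

For $n<m$, the function $\phi_m-\phi_n$ has slope at least $2$. So with $\phi$ in place of $P$, the bracket in \eqref{eq:G} is at most $\phi_m(y)-2(y-y_m)$. Replacing $\phi$ by $P$ changes it by at most $2\ell+2|y|+2(y-y_m)$. Hence $G_m(y)\le\phi_m(y)+2\ell+2|y|$. On the other hand, $G_m(z_m)\ge P_m(z_m)\ge\phi_m(z_m)-1-|z_m|$. Subtracting, and using $\ell\le3$, gives \eqref{eq:peak}.
\end{proof}

\subsection{Difference profiles}
Let $f$ be evolved from time $0$, and put $D_m=f_{m+1}-f_m$. By Proposition \ref{prop:SH} and continuity, $D_m(\cdot,t)$ is nondecreasing for all $t>0$. The next two lemmas are versions of facts used in \cite{BGH21,Bha22,Dau23}.

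\begin{lemma}\label{lem:level}
Almost surely there is a countable set $\cV\subset\RR$ with the following property. Let $p=(x,t)$ satisfy $D_m(p)\notin\cV$, and let $\gamma_m$ and $\gamma_{m+1}$ be optimizers to $p$ for $f_m$ and $f_{m+1}$. Then for all $r\in(0,t)$,
\[
D_m(\gamma_m(r),r)<D_m(p)<D_m(\gamma_{m+1}(r),r),
\]
and in particular $\gamma_m(r)<\gamma_{m+1}(r)$.
\end{lemma}
\begin{proof}
Let $\cV$ consist of the values of the $D_m$ at the points of rational geodesics that have positive rational time. By \eqref{eq:dp}, $D_m$ is nondecreasing along $\gamma_m$ and nonincreasing along $\gamma_{m+1}$. If one of the two inequalities were an equality, $D_m$ would equal $D_m(p)$ on a segment of a geodesic. Lemma \ref{lem:germs}(b) would then give $D_m(p)\in\cV$.
\end{proof}

Now let $g$ have size $2$, and put $\cE=g_2-g_1$. Let $\NC$ be the set of points near which $\cE$ is not constant. It is closed in the half-plane $\RR\times(-\infty,T)$.

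\begin{lemma}\label{lem:NC}
Almost surely, every point of $\NC$ has at least two forward germs.
\end{lemma}
\begin{proof}
Take $q_n\to p$ with $\cE(q_n)\ne\cE(p)$. Along a subsequence, optimizers from $q_n$ for $g_1$ and $g_2$ converge to optimizers from $p$. Suppose that these two limits shared an interior point $u$. By Lemma \ref{lem:germs}(a), both optimizers from $q_n$ would pass through $u$ for large $n$. Equality in \eqref{eq:dp} would give $\cE(q_n)=\cE(u)=\cE(p)$, a contradiction.
\end{proof}

\subsection{Two estimates on a time line}
We say that $f$ \emph{splits} in an interval $I$ if there are $x_1\le\dots\le x_\ell$ in $I$ such that
\[
(f_{m+1}-f_m)(x_m)<(f_{m+1}-f_m)(x_{m+1})\qquad\text{for all }m<\ell.
\]
Let $f$ and $g$ be independent stationary data of sizes $\ell$ and $k$, and fix $\rho\in(0,1)$. With $a,w$ as in \eqref{eq:aw}, define the events
\begin{align*}
\Split&=\{f\text{ and }g\text{ both split in }[-w,w]\},\\
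\Rgt_{i,j}&=\{(f_i+g_j)(y)\le(f_i+g_j)(w)+a\text{ for all }y\in[w,w+\rho]\},\\
\Lft_{i,j}&=\{(f_i+g_j)(y)\le(f_i+g_j)(-w)+a\text{ for all }y\in[-w-\rho,-w]\}.
\end{align*}
The following two results are proved in the appendix.

\begin{proposition}\label{prop:line}
We have
\[
\PP(\Split)\le C\eps^{(1-3\eta)\kappa_{\ell,k}},\qquad
\PP(\Split\cap\Lft_{i,j}\cap\Rgt_{i,j})\le C\eps^{(1-3\eta)\kappa^{i,j}_{\ell,k}}.
\]
\end{proposition}

\begin{lemma}\label{lem:count}
Let $\ell=3$ and $R\ge1$, and put $I_n=[nw/2-w,nw/2+w]$. Let $N$ be the number of integers $n$ with $|nw/2|\le R+1$ such that $f$ splits in $I_n$. Then $\PP(N>\eps^{-3\eta})$ decays faster than any power of $\eps$.
\end{lemma}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:upper}}

\subsection{The lower bounds}
In this subsection, $f$ is evolved upward from time $0$, and $g$ has size $2$ and is evolved downward from time $4$. Let $K=[-R,R]\times[1,2]$. Let $\cF_t$ be generated by the data $f$ and by $\cL$ on the time interval $[0,t]$. A random finite measure on $K$ is \emph{adapted} if, for each $t$, its restriction to times at most $t$ is $\cF_t$-measurable.

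\begin{proposition}\label{prop:adapted}
Let $\alpha\in(1,3]$. Let $\mu$ be an adapted measure which is non-zero with positive probability. Suppose that almost surely
\begin{equation}\label{eq:frost}
\sup_J\ \mu(\RR\times J)/|J|^{\alpha/3}<\infty,
\end{equation}
where $J$ ranges over intervals. Then for each $\beta\in(0,\alpha-1)$, with positive probability $\dimT(\supp\mu\cap\NC)\ge\beta/3$.
\end{proposition}
\begin{proof}
Restrict $\mu$ to those times $t$ for which the supremum in \eqref{eq:frost} over $J\subset[1,t]$ is at most a large constant. The new measure is adapted, and it is still non-zero with positive probability. So we may assume that $\mu(\RR\times J)\le C|J|^{\alpha/3}$ for a deterministic $C$. Choose $\eta$ with $\beta<\alpha-1-3\eta$.

\emph{The weights.} Tile the strip $\RR\times(1,2]$ by boxes $Q=[x_Q,x_Q+\eps^2)\times(t_Q-\eps^3,t_Q]$, with $x_Q\in\eps^2\ZZ$ and $t_Q\in\eps^3\ZZ$. Put $x_Q'=x_Q+\eps^2$ and
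\[
\Delta_Q=\cE(x_Q',t_Q)-\cE(x_Q,t_Q)\ge0.
\]
For a constant $A$, call $Q$ \emph{regular} if $\Delta_Q\le A\eps^{1-\eta}$ and every optimizer $\sigma$ for $g_1$ or $g_2$ from $(x_Q,t_Q)$ or $(x_Q',t_Q)$ satisfies
\[
|\sigma(t_Q+u)-\sigma(t_Q)|\le Au^{2/3-\eta}\qquad\text{for }0<u\le1.
\]
Let $Y_Q=\eps^{-2}\Delta_Q\mathbf 1\{Q\text{ is regular}\}$. This variable is independent of $\cF_{t_Q}$, and $\EE Y_Q\le2$ by Proposition \ref{prop:SH}.

Let $\Omega_A$ be the event that, at all scales, every box with $x_Q\in[0,1)$ is regular. By Proposition \ref{prop:inputs}(ii) and H\"older continuity, $\PP(\Omega_A)\to1$ as $A\to\infty$. The law of $Y_Q$ does not depend on $x_Q$. Summing over the $\eps^{-2}$ boxes of a row with $x_Q\in[0,1)$, we get
\[
\EE Y_Q\ge\EE\big[(\cE(1,t_Q)-\cE(0,t_Q))\mathbf 1_{\Omega_A}\big].
\]
The increment on the right has mean $2$ and bounded second moment. We may therefore fix $A$ so that $\EE Y_Q\ge1$ for all $Q$ and $\eps$.

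\emph{A bound that uses only a short strip.} Let $h\in[\eps,1]$ be dyadic, and let $y_\pm=x_Q\pm(A+1)h^{2-3\eta}$. Abbreviate $\cL(x;y)=\cL(x,t_Q;y,t_Q+h^3)$. If $Q$ is regular, then at time $t_Q+h^3$ a $g_2$-optimizer from $(x_Q',t_Q)$ is at some $y\le y_+$. By \eqref{eq:dp} and \eqref{eq:quad},
\[
g_2(x_Q',t_Q)-g_2(x_Q,t_Q)\le\cL(x_Q';y)-\cL(x_Q;y)\le\cL(x_Q';y_+)-\cL(x_Q;y_+).
\]
Using a $g_1$-optimizer from $(x_Q,t_Q)$ in the same way, the increment of $g_1$ is at least $\cL(x_Q';y_-)-\cL(x_Q;y_-)$. Hence $Y_Q\le W_{Q,h}$, where
\[
W_{Q,h}=\eps^{-2}\big(\cL(x_Q';y_+)-\cL(x_Q;y_+)-\cL(x_Q';y_-)+\cL(x_Q;y_-)\big)\ge0.
\]
This variable depends only on $\cL$ in the time interval $[t_Q,t_Q+h^3]$. The formula for the mean of $\cL$ gives
\[
\EE W_{Q,h}=2(y_+-y_-)/h^3\le Ch^{-1-3\eta}.
\]

\emph{The two moments.} Let $\nu_\eps$ place mass $\mu(Q)Y_Q$ at $(x_Q,t_Q)$ for each $Q$. Its expected total mass is at least $\EE\mu(K)>0$. Consider the energy
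\[
\mathcal I_\eps=\sum_{Q,Q'}\mu(Q)\mu(Q')Y_QY_{Q'}\max(|t_Q-t_{Q'}|,\eps^3)^{-\beta/3}.
\]
For pairs with $t_Q=t_{Q'}$, use $Y_{Q'}\le A\eps^{-1-\eta}$ and $\sum_{Q'}\mu(Q')\le C\eps^\alpha$. Their expected contribution is at most $C\eps^{\alpha-1-\eta-\beta}$.

For pairs with $t_{Q'}-t_Q\in[h^3,8h^3)$, replace $Y_Q$ by $W_{Q,h}$. Then $\mu(Q)\mu(Q')W_{Q,h}$ is $\cF_{t_{Q'}}$-measurable, so in expectation $Y_{Q'}$ may be replaced by $2$. Next bound $\sum_{Q'}\mu(Q')$ by $Ch^\alpha$. Finally, $W_{Q,h}$ is independent of $\mu(Q)$. These pairs thus contribute at most $Ch^{\alpha-1-3\eta-\beta}$. Summing over dyadic $h$ gives $\sup_\eps\EE\mathcal I_\eps<\infty$.

The squared mass of $\nu_\eps$ is at most $\mathcal I_\eps$. By the Paley--Zygmund and Markov inequalities, with probability at least $c$ the mass is at least $c$ and $\mathcal I_\eps\le C$. With probability at least $c$, this happens for infinitely many $\eps$. A subsequential weak limit $\nu$ is then non-zero, and its time marginal has finite $\beta/3$-energy. Each atom of $\nu_\eps$ is a corner of a box which meets $\supp\mu$ and on whose top edge $\cE$ is not constant. So $\nu$ is supported on $\supp\mu\cap\NC$, and the energy criterion for Hausdorff dimension completes the proof.
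\end{proof}

\begin{lemma}\label{lem:22}
Almost surely, $\dim\cS_{2,1}\ge4$ and $\dim\cS_{2,2}\ge3$.
\end{lemma}
\begin{proof}
Let $f$ have size $2$, and write $D=D_1$. We first recall the slicing inequality: for any $S\subset\RR\times(0,\infty)$ and Lebesgue-almost every $b$,
\begin{equation}\label{eq:slice}
\dim(S\cap\{D=b\})\le\max(\dim S-1,0).
\end{equation}
Indeed, if a compact part of the half-plane is fixed and its intersection with $S$ is covered by sets $U_n$ of diameters $r_n$, then H\"older continuity gives $\int\sum_{n:\,b\in D(U_n)}r_n^\beta\,db\le C\sum_nr_n^{\beta+1-\eta}$.

For each fixed $t$, the function $D(\cdot,t)$ a.s.\ takes every real value. So a.s.\ every level set of $D$ has $\dimT=1$. For $b\notin\cV$, the level set lies in $\cS_{2,1}$ by Lemma \ref{lem:level}. Now \eqref{eq:slice} gives $\dim\cS_{2,1}\ge4$.

Next fix $b$. For $t\in[1,2]$, let $x_b(t)$ be the leftmost solution in $[-R,R]$ of $D(x,t)=b$, if there is one. Let $\mu_b$ be the image of Lebesgue measure on the set of such times under $t\mapsto(x_b(t),t)$. This measure is adapted, is supported on $\{D=b\}$, and satisfies \eqref{eq:frost} with $\alpha=3$. For large $R$ it is non-zero with positive probability.

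Let $\beta<2$. By Proposition \ref{prop:adapted}, $\dim(\{D=b\}\cap\NC)\ge\beta$ with positive probability. By Fubini's theorem, with positive probability this holds for a set of $b$ of positive measure. For $b\notin\cV$, the intersection lies in $\cS_{2,2}$ by Lemmas \ref{lem:level} and \ref{lem:NC}. So \eqref{eq:slice} gives $\dim\cS_{2,2}\ge\beta+1$ with positive probability, and Lemma \ref{lem:01} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:32}
Almost surely, $\dimT\cS_{3,1}\ge2/3$ and $\dimT\cS_{3,2}\ge1/3$.
\end{lemma}
\begin{proof}
Let $f$ have size $3$, and let $\Psi=(D_1,D_2)\colon K\to\RR^2$. For $b\in\Psi(K)$, let $p(b)$ be the earliest point of $\Psi^{-1}(b)$, choosing the leftmost in case of a tie. Let $\mu$ be the image under $b\mapsto p(b)$ of Lebesgue measure on $\Psi(K)$. Since we chose the earliest point, $\mu$ is adapted.

\emph{The support of $\mu$ lies in $\cS_{3,1}$.} Call $p$ \emph{generic} if $D_1(p),D_2(p)\notin\cV$. Then $\mu$-almost every point is generic. By Lemma \ref{lem:level}, optimizers $\gamma_1,\gamma_2,\gamma_3$ to a generic point are disjoint on their open time interval. By Proposition \ref{prop:inputs}(iii) and Lemma \ref{lem:germs}(a), the existence of three such optimizers passes to limits.

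\emph{For large $R$, the measure is non-zero with positive probability.} Take $(z_1,z_2,z_3)=(-R,0,R)$. Suppose that \eqref{eq:peak} holds, and that the bound in Proposition \ref{prop:inputs}(i) holds for $s=0$ and $t\in[1,2]$ with a fixed large constant. These two events are independent and have positive probability. If $H$ is large enough in terms of $R$, then for $(x,t)\in K$ the maximizer defining $f_m(x,t)$ is within distance $1$ of $z_m$. So, uniformly on $K$,
\[
f_m(x,t)=f_m(z_m)-(x-z_m)^2/t+O(R).
\]
Consequently there are $c_1,c_2$, not depending on $(x,t)$, such that
\[
D_1+D_2=c_1+4xR/t+O(R),\qquad D_1-D_2=c_2+2R^2/t+O(R).
\]
Compare these values on opposite sides of $K$. For large $R$, the Poincar\'e--Miranda theorem shows that the image of $(D_1+D_2-c_1,\,D_1-D_2-c_2)$ contains $[-R^2,R^2]\times[5R^2/4,7R^2/4]$. Thus $\Psi(K)$ has positive area.

\emph{The measure satisfies \eqref{eq:frost} with $\alpha=2-7\eta$.} Let $J=[r,r+\eps^3]\subset[1,2]$ with $r\in\eps^3\ZZ$, and put $r^-=r-\eps^3$. Let $p=(x,t)\in K$ be generic with $t\in J$, and choose $n$ with $|x-nw/2|\le w/4$. By Proposition \ref{prop:inputs}(ii), once $\eps$ is below a random threshold not depending on $p$, the three points $\gamma_m(r^-)$ lie in $I_n$. Lemma \ref{lem:level} then shows that $f(\cdot,r^-)$ splits in $I_n$.

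By Proposition \ref{prop:SH}, Lemma \ref{lem:count} and the Borel--Cantelli lemma, for all small $\eps$ and all $r$ there are at most $\eps^{-3\eta}$ such $n$. By H\"older continuity, each set $\Psi(K\cap(I_n\times J))$ has area at most $Cw^{1-\eta}\le C\eps^{2-4\eta}$, with $C$ random. Therefore $\mu(\RR\times J)\le C\eps^{2-7\eta}$, which implies \eqref{eq:frost}.

The mass distribution principle now gives $\dimT\cS_{3,1}\ge(2-7\eta)/3$ with positive probability. Proposition \ref{prop:adapted} and Lemma \ref{lem:NC} give $\dimT\cS_{3,2}\ge(1-8\eta)/3$ with positive probability. Apply Lemma \ref{lem:01} and let $\eta\to0$.
\end{proof}

\subsection{The upper bounds}
Fix $\ell,k\le3$. Let $f^{(1)},f^{(2)},\dots$ and $g^{(1)},g^{(2)},\dots$ be stationary data of sizes $\ell$ and $k$, independent of one another and of $\cL$.

\begin{lemma}\label{lem:local}
Almost surely, the following holds for every $p=(x,t)$ and every choice of $\ell$ backward germs at $p$. For each rational $s<t$ close enough to $t$, the germs have representatives $\gamma_1<\dots<\gamma_\ell$ on $[s,t)$, each the unique geodesic between its endpoints. Let $u_m$ be the point of $\gamma_m$ at time $(s+t)/2$. Then there are an index $n$ and a neighbourhood $U$ of $p$ such that the data $f=f^{(n)}$, evolved from time $s$, satisfy
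\begin{equation}\label{eq:local}
f_m(q)=f_m(u_m)+\cL(u_m;q)\qquad\text{for all }q\in U\text{ and }m\le\ell.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is Lemma \ref{lem:germs}(c),(d). By Proposition \ref{prop:inputs}(iii), there are $\delta\in(0,1)$ and a small compact neighbourhood $U$ of $p$ such that every geodesic from $(y,s)$ to $U$ with $|y-\gamma_m(s)|\le2\delta$ passes through $u_m$. Choose rationals $z_1<\dots<z_\ell$ with $|z_m-\gamma_m(s)|<\delta$. By Proposition \ref{prop:inputs}(i),
\[
M=\max_m\ \sup_{q\in U,\,y\in\RR}\big(\cL(y,s;q)-\cL(z_m,s;q)+4|y|+4|z_m|+7\big)<\infty.
\]
Choose an integer $H>M/\delta$. There are countably many choices of $(z,H)$, so by Lemma \ref{lem:peak}, almost surely each of them is realized in \eqref{eq:peak} by some $f^{(n)}$. For this $n$, any $q\in U$ and any $y$ with $|y-z_m|\ge\delta$,
\[
f_m(y)+\cL(y,s;q)<f_m(z_m)+\cL(z_m,s;q).
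\]
Hence every $f_m$-optimizer to $q$ starts within $\delta$ of $z_m$, and so passes through $u_m$.
\end{proof}

\begin{proposition}\label{prop:upper}
For $(\cS,\kappa)$ as in Theorem \ref{thm:upper}, almost surely $\cS=\emptyset$ if $\kappa>5$, and $\dim\cS\le5-\kappa$ otherwise.
\end{proposition}
\begin{proof}
We treat $\cS=\cS^{i,j}_{\ell,k}$. For $\cS_{\ell,k}$, omit everything that concerns the link.

\emph{Marked boxes.} A \emph{label} consists of rationals $s<T$, indices $n,n'$, a rational $\rho\in(0,1)$, and a rational closed rectangle $K'\subset\RR\times(s,T)$. Given a label, evolve $f=f^{(n)}$ upward from $s$ and $g=g^{(n')}$ downward from $T$. For small $\eps$, consider the grid boxes $[x_0,x_0+\eps^2]\times[r,r+\eps^3]$ that meet $K'$, and put $r^-=r-\eps^3$ and $r^+=r+2\eps^3$. \emph{Mark} a box if $\Split\cap\Lft_{i,j}\cap\Rgt_{i,j}$ holds for the pair $f(x_0+\cdot,r^-)$, $g(x_0+\cdot,r^+)$.

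After recentring, this is a pair of independent stationary data, by Proposition \ref{prop:SH} and the independence of $\cL$ on disjoint time intervals. By Proposition \ref{prop:line}, the expected number of marked boxes is at most $C\eps^{-5+(1-3\eta)\kappa}$. Each box has diameter at most $2\eps$. Let $\mathcal X$ be the set of points that lie in a marked box for infinitely many $\eps$. If $\kappa>5$ and $\eta$ is small, then $\mathcal X$ is a.s.\ empty. If $\kappa\le5$, then $\dim\mathcal X\le5-(1-3\eta)\kappa$ a.s. There are countably many labels and $\eta$ is arbitrary. So it suffices to show that every $p=(x,t)\in\cS$ belongs to $\mathcal X$ for some label.

\emph{Choice of label.} Apply Lemma \ref{lem:local} to the chosen backward germs, and its time reversal to the chosen forward germs. This gives $s,T,n,n'$, a neighbourhood $U$, and points $u_m$ and $v_m$ such that \eqref{eq:local} holds and $g_m(q)=\cL(q;v_m)+g_m(v_m)$ on $U$. Taking $s$ and $T$ close enough to $t$, we may assume that $u_i$, $p$ and $v_j$ lie on one geodesic. Choose $\rho$ with $[x-2\rho,x+2\rho]\times\{t\}\subset U$, and choose $K'$ containing $p$. Consider a box containing $p$, with $\eps$ small.

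\emph{The splitting event.} Let $q_m=(\gamma_m(r^-),r^-)$. By Proposition \ref{prop:inputs}(ii), these points lie in $U$, and $|\gamma_m(r^-)-x_0|\le w$. By \eqref{eq:local},
\begin{align*}
&(f_{m+1}-f_m)(q_{m+1})-(f_{m+1}-f_m)(q_m)\\
&\qquad=\cL(u_m;q_m)+\cL(u_{m+1};q_{m+1})-\cL(u_m;q_{m+1})-\cL(u_{m+1};q_m).
\end{align*}
The geodesics from $u_m$ to $q_m$ and from $u_{m+1}$ to $q_{m+1}$ are unique and disjoint. So \eqref{eq:quad} is strict, and the displayed quantity is positive. The same argument applies to $g$ at time $r^+$. Thus $\Split$ holds.

\emph{The link.} For $q\in U$ we have
\[
\cL(u_i;q)+\cL(q;v_j)\le\cL(u_i;v_j)=\cL(u_i;p)+\cL(p;v_j).
\]
Hence the maximum of $f_i+g_j$ over $U$ is attained at $p$. By H\"older continuity, moving the time from $t$ to $r^\pm$, or the position from $x$ to $x_0\pm w$, changes $f_i$ and $g_j$ by $o(a)$, uniformly near $p$. So $\Lft_{i,j}$ and $\Rgt_{i,j}$ hold for all small $\eps$, and the box is marked.
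\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For $(\ell,k)\ne(3,3)$ we have $\kappa_{\ell,k}\le4$, while $\kappa_{3,3}=6$. For linked germs, \eqref{eq:kappa} gives
\[
\kappa^{1,1}_{1,1}=2,\qquad\kappa^{i,1}_{2,1}=4,\qquad\kappa^{i,1}_{3,1}=7,\qquad
\kappa^{1,2}_{2,2}=\kappa^{2,1}_{2,2}=6,\qquad\kappa^{1,1}_{2,2}=\kappa^{2,2}_{2,2}=7.
\]
The values are symmetric under time reversal, and they increase when germs are added. So $\kappa^{i,j}_{\ell,k}>5$ whenever $\ell+k\ge4$. By Proposition \ref{prop:upper}, only the lower bounds remain.

The set $\cS_{1,1}$ is the plane. The other sets $\cS_{\ell,k}$ are covered by Lemmas \ref{lem:22} and \ref{lem:32} and time reversal. The set $\cS^{1,1}_{1,1}$ contains the interior of a geodesic, so it has $\dimT=1$ and $\dim\ge3$. Finally, the set in Proposition \ref{prop:bha} is contained in the union of the four sets $\cS^{i,1}_{2,1}$ and $\cS^{1,j}_{1,2}$. These are exchanged by reflection and time reversal. By Lemma \ref{lem:01} they have the same deterministic value of $\dimT$, which is therefore at least $1/3$.
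\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:dau}, every type has at most three rows and three columns. By Theorem \ref{thm:upper}, it is not $3\times3$, and if it is non-zero then $\ell+k\le3$. This leaves eight zero matrices and seven non-zero ones, which are those in the table.

Suppose that two backward germs at $p$ are linked to the same forward germ. By Lemma \ref{lem:germs}(b), there are two rational geodesics that are disjoint just before $p$ and meet at $p$. Two rational geodesics intersect in a connected set, so $p$ is their first common point. Hence there are countably many such $p$.

To see that they are dense, take a rational point $(x,s)$ and a small rational $\delta>0$. By Proposition \ref{prop:inputs}(iii), the geodesics from $(x,s)$ and $(x+\delta,s)$ to $(x,s+1)$ merge at a point that tends to $(x,s)$ as $\delta\to0$. At this point two backward germs are linked to one forward germ. By the first paragraph, its type is the transpose of $(1\ 1)$. Time reversal gives the same conclusions for $(1\ 1)$.

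For each of the other thirteen types, let $\cS$ be the corresponding set $\cS_{\ell,k}$ or $\cS^{i,j}_{\ell,k}$. It contains all points of that type. By Theorem \ref{thm:upper} and Lemma \ref{lem:01}, it has the tabulated dimension $\delta$ in every open set. If $\delta\le2$, the lower bounds above also give $\dimT(\cS\cap V)=\delta/3$ for every non-empty open $V$. A point of $\cS$ of a different type has an additional germ or an additional link. By Theorem \ref{thm:upper} and the countability just proved, such points form a set of dimension less than $\delta$, and hence with $\dimT$ less than $\delta/3$. Removing them changes neither conclusion.
\end{proof}

\section{An open question}
Our lower bounds use only the temporal regularity of the measures involved. This is enough for the metric $d$, but not for the Euclidean metric. A box of size $\eps^2\times\eps^3$ can be covered by one square of side $\eps^2$, or by $\eps^{-1}$ squares of side $\eps^3$. So a type of dimension $\delta$ has Euclidean dimension at most $\min(\delta/2,(\delta+1)/3)$.

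\begin{problem}
Show that this bound is attained for all fifteen types. In particular, show that the points of types $0_{2\times2}$ and $0_{3\times2}$ have Euclidean dimensions $4/3$ and $1/2$.
\end{problem}

For this one would need to know that two such points at times $h^3$ apart are rarely much closer than $h^2$ in space.

\section{Appendix: The proofs of Proposition \ref{prop:line} and Lemma \ref{lem:count}}
For lines $P_1,\dots,P_m$ and a base point $x'$, define the Brownian last passage process
\[
\Lambda_m(u)=\max_{x'+u=y_1\ge\dots\ge y_m\ge y_{m+1}=x'}\ \sum_{n=1}^m\big(P_n(y_n)-P_n(y_{n+1})\big),\qquad u\ge0.
\]
It depends only on the increments of the lines to the right of $x'$. Let $\Ord(x,u)$ be the event that
\[
(P_{m+1}-P_m)(y)\le(P_{m+1}-P_m)(x)+2a\qquad\text{for all }m<\ell\text{ and }y\in[x-u,x].
\]

\begin{lemma}\label{lem:det}
Suppose that $f$ splits in $I=[x,x']$ and that each line oscillates by at most $a$ on $I$. Then $\Ord(x,u)$ holds for every $u>0$, and for all $m\le\ell$ and $u\ge0$,
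\begin{equation}\label{eq:dom}
f_m(x'+u)-f_m(x')\ge\Lambda_m(u)-2ma.
\end{equation}
\end{lemma}
\begin{proof}
Let $G_m(y;z)$ be the maximum in \eqref{eq:G} under the constraint $y_m=z$; for $m=1$ only $z=y$ is allowed. Let $M_m(z)=\max_{z'\le z}(P_{m+1}-P_m)(z')$. Then
\begin{equation}\label{eq:rec}
G_m(y)=\max_zG_m(y;z),\qquad G_{m+1}(y)=\max_z\big(M_m(z)+G_m(y;z)\big).
\end{equation}
Let $x_1\le\dots\le x_\ell$ witness the splitting. We construct points $\tau_m\in[x,x_m]$ such that $G_m(x_m)=G_m(x_m;\tau_m)$, starting with $\tau_1=x_1$.

Given $\tau_m$, let $z\le x_{m+1}$ attain the second maximum in \eqref{eq:rec} for $y=x_{m+1}$. Then
\[
M_m(\tau_m)\le(G_{m+1}-G_m)(x_m)<(G_{m+1}-G_m)(x_{m+1})\le M_m(z).
\]
So $M_m(z)$ is attained at some $\tau_{m+1}\in(\tau_m,z]$. The choice $y_{m+1}=\tau_{m+1}$, $y_m=z$ is optimal for $G_{m+1}(x_{m+1})$, which completes the induction.

At $\tau_{m+1}\in I$, the function $P_{m+1}-P_m$ equals its running maximum. Since it oscillates by at most $2a$ on $I$, we obtain $\Ord(x,u)$.

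Since $\tau_m\in I$, we also have $G_m(x_m)\le P_m(x')+ma$. Replacing every $y_n$ in \eqref{eq:G} by $\min(y_n,x_m)$ shows that $G_m(x')\le G_m(x_m)+ma$. Finally, $G_m(x'+u)\ge P_m(x')+\Lambda_m(u)$. These three inequalities give \eqref{eq:dom}.
\end{proof}

\begin{lemma}\label{lem:BM}
Fix $u_0,\rho>0$, and let $\Lambda_i$ and $\Lambda'_j$ be built from independent families of lines. Then for $u\le u_0$ and $b>0$,
\begin{align}
\PP(\Ord(x,u))&\le C(a/\sqrt u)^{(1-\eta)\binom\ell2},\label{eq:BM1}\\
\PP(\Lambda_i+\Lambda_j'\le b\text{ on }[0,\rho])&\le Cb^{(1-\eta)ij}.\label{eq:BM2}
\end{align}
\end{lemma}
\begin{proof}
On a bounded interval, the density of the lines with respect to driftless Brownian motions has all moments. By H\"older's inequality, it is enough to prove the bounds without drift and with $\eta=0$. By scaling, we may use standard Brownian motions, $u=1$ and $\rho=2$, and we may assume $a,b\le1$.

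For $z_1>\dots>z_n$, let $\Delta(z)=\prod_{m<m'}(z_m-z_{m'})$. Start $n$ Brownian motions at $z$ and kill them when two collide. By the Karlin--McGregor formula \cite{KM59} and the Harish-Chandra--Itzykson--Zuber formula \cite{IZ80}, their density at time $1$ is
\begin{equation}\label{eq:KM}
(2\pi)^{-n/2}e^{-(|z|^2+|y|^2)/2}\det\big[e^{z_my_{m'}}\big]\le C\Delta(z)\Delta(y)e^{-(|z|-|y|)^2/2}.
\end{equation}
On $\Ord(x,1)$, the processes $v\mapsto P_m(x-v)-P_m(x)-3am$ do not collide before time $1$. Integrating \eqref{eq:KM} gives \eqref{eq:BM1}.

By \cite{OY02}, the process $\Lambda_i$ has the law of the top curve of an $i$-dimensional Dyson Brownian motion $X$ started at $0$. This is the Doob transform by $\Delta$ of the killed process above. Let $X'$ be the corresponding process for $\Lambda'_j$, and let $Y$ consist of the curves $2b-X'_n$, listed in decreasing order. On the event in \eqref{eq:BM2}, all curves of $Y$ stay above all curves of $X$ during $[b^2,b^2+1]$.

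Condition on $z=(Y(b^2),X(b^2))$, which we may assume is decreasing. Undoing the two Doob transforms and applying \eqref{eq:KM} with $n=i+j$ bounds the conditional probability by
\[
\frac{C\Delta(z)(1+|z|)^C}{\Delta(X(b^2))\Delta(Y(b^2))}=C(1+|z|)^C\prod_{m\le i,\,n\le j}\big(Y_n(b^2)-X_m(b^2)\big).
\]
The law of $z/b$ does not depend on $b$ and has all moments. Taking expectations gives $Cb^{ij}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
Let $\Osc$ be the event that each of the $\ell+k$ lines oscillates by at most $a$ on $[-w,w]$. By \eqref{eq:aw}, $\PP(\Osc^c)$ decays faster than any power of $\eps$. By Lemma \ref{lem:det}, \eqref{eq:BM1} and the independence of $f$ and $g$,
\begin{equation}\label{eq:first}
\PP(\Split)\le\PP(\Osc^c)+Ca^{(1-\eta)\kappa_{\ell,k}}.
\end{equation}

Let $\mathcal G$ be generated by all the lines on $(-\infty,w]$. The events $\Osc$, $\Split$ and $\Lft_{i,j}$ belong to $\mathcal G$. On $\Osc\cap\Split\cap\Rgt_{i,j}$, the bound \eqref{eq:dom} gives $\Lambda_i+\Lambda'_j\le13a$ on $[0,\rho]$, with base point $w$. This last event is independent of $\mathcal G$. By \eqref{eq:BM2}, for any $B\in\mathcal G$ contained in $\Split$,
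\begin{equation}\label{eq:step}
\PP(B\cap\Rgt_{i,j})\le\PP(\Osc^c)+Ca^{(1-\eta)ij}\,\PP(B).
\end{equation}

Put $i'=\ell+1-i$ and $j'=k+1-j$. The reflection in Proposition \ref{prop:SH} preserves $\Split$, since we may replace each witness $x_m$ by $-x_{\ell+1-m}$, and similarly for $g$. It exchanges $\Lft_{i,j}$ with $\Rgt_{i',j'}$. Thus
\[
\PP(\Split\cap\Lft_{i,j})=\PP(\Split\cap\Rgt_{i',j'}).
\]
Apply \eqref{eq:step} first with $B=\Split\cap\Lft_{i,j}$, and then with $B=\Split$ and the indices $i',j'$. Together with \eqref{eq:first}, this gives
\[
\PP(\Split\cap\Lft_{i,j}\cap\Rgt_{i,j})\le C\PP(\Osc^c)+Ca^{(1-\eta)(\kappa_{\ell,k}+ij+i'j')}.
\]
Since $a^{1-\eta}\le\eps^{1-3\eta}$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Let $\Osc$ now be the event that each line oscillates by at most $a$ on each of the intervals $I_n$ in question. Its complement again has superpolynomially small probability. Let $e_n$ be the left endpoint of $I_n$.

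Suppose that $\Osc$ holds and that $f$ splits in $I_{n_1},\dots,I_{n_M}$, where $n_1<\dots<n_M$. By Lemma \ref{lem:det}, the event $\Ord(e_{n_1},1)$ holds, and so does $\Ord(e_{n_m},e_{n_m}-e_{n_{m-1}})$ for each $2\le m\le M$. These $M$ events involve increments on disjoint intervals, so they are independent.

We bound their probabilities by \eqref{eq:BM1} and sum over the indices. There are at most $C/w$ choices of $n_1$, and $w^{-1}a^{3(1-\eta)}\le1$. Each gap $v=n_m-n_{m-1}$ contributes at most
\[
\sum_{v\ge1}\min\Big(1,\,C\big(a^2/(vw)\big)^{3(1-\eta)/2}\Big)\le Ca^2/w=C\eps^{-2\eta},
\]
because $3(1-\eta)/2>1$. Hence $\EE\big[\binom NM\mathbf 1_{\Osc}\big]\le C_M\eps^{-2\eta M}$. Markov's inequality gives $\PP(N>\eps^{-3\eta})\le\PP(\Osc^c)+C_M\eps^{\eta M}$ for every $M$.
\end{proof}

\end{document}
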